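\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\tol}{\mathrm{TOL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\D}{\mathcal D}
\newcommand{\work}{\mathcal W}
\newcommand{\Lam}{\mathrm{Lam}}

\title{Optimal work of multilevel samplers\\ in arbitrary heterogeneous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the work needed to compute a linear functional of the solution of a uniformly elliptic equation depends on the finest length scale, $\delta$, of its coefficient. We assume no periodicity, stationarity, continuity or separation of scales. Mesh hierarchies then need work of order at least $\delta^{-d}$, and lattice random walks need $\delta^{-2}$. We show that, in every dimension and for every fixed tolerance, a power of $\log(1/\delta)$ suffices. More precisely, for $\delta\le\tol$ the work is at most
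\[
\tol^{-2}J^{\,C\log\log\min\{J,1/\tol\}},\qquad J=\log_2(1/\delta).
\]
The main step is an unbiased estimator of the finite element value on a mesh of size $2^{-L}$, with bounded variance and expected work $L^{C\log\log L}$, for any measurable uniformly elliptic coefficient. We also prove that the exponent of $J$ is optimal up to a constant factor among all randomized algorithms, already for scalar two-phase media in the plane. In particular, no algorithm has work polynomial in both $\log(1/\delta)$ and $1/\tol$.
\end{abstract}

\section{Introduction}

Multilevel Monte Carlo (MLMC) methods originate with Heinrich~\cite{Hei98} and Giles~\cite{Gil08}. They were brought to elliptic partial differential equations with random coefficients in~\cite{BSZ,CGST,TSGU}. Their cost is governed by a weak rate, a strong rate, and the work $h^{-d\gamma}$ of one sample on a mesh of size $h$ in $d$ dimensions. Haji-Ali, Nobile, von Schwerin and Tempone~\cite{HNST} optimized the whole hierarchy under these models and found that little can be gained over a well-chosen geometric one. A recent optimization in Banach spaces is given in~\cite{KNSV}.

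Two obstacles remain however the meshes are chosen. A solver that visits every unknown has $\gamma\ge1$. Moreover, the error models become accurate only when the mesh resolves the coefficient, and the regime before that point was left open in~\cite{HNST}. In a porous or composite medium with features of size $\delta$, the hierarchy must reach $h\lesssim\delta$ even for a modest tolerance. One sample then costs $\delta^{-d}$.

The known ways around this cost rely on structure or remain polynomial in $1/\delta$. Scale separation is used in~\cite{ABS} and stationarity in~\cite{Mou}. Methods for general $L^\infty$ coefficients~\cite{BH,MP,Owh} read the entire coefficient. The optimal randomized methods of~\cite{Hei06}, grid-free walks~\cite{SSJC} and the exact diffusion samplers of~\cite{BJL} require differentiable diffusion coefficients. A random walk on the voxel lattice needs about $\delta^{-2}$ steps to cross the domain. General sublinear-time linear solvers have a cost that is polynomial in the condition number of a diagonally dominant matrix~\cite{AKP}, or exponential in the degree of the approximating polynomial~\cite{GL}. To our knowledge, work that is subpolynomial in $1/h$ and polynomial in $1/\tol$ has been obtained for general coefficients only on a quantum computer~\cite{DP}.

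In this work, we show that both obstacles can be removed for linear quantities of interest. We sample individual basis functions from the mesh hierarchy and never solve on a whole mesh. This gives an unbiased estimator of the finite element value with bounded variance and work $h^{-o(1)}$, uniformly over all measurable coefficients of bounded contrast. In the notation of~\cite{HNST}, $\gamma$ may be taken arbitrarily small. We then prove that the remaining dependence on $\delta$, including its doubly logarithmic exponent, cannot be avoided.

Several ingredients are classical. The upper bound uses Monte Carlo evaluation of a Neumann series~\cite{FL}, random truncation~\cite{RG}, and sampling by squared magnitudes~\cite{FKV,VdN}. Its decomposition of matrix powers is related to the low-rank structure found in~\cite{BH}. The lower bound uses sequential laminates~\cite{Mil} and paired primal and dual cell energies, as in~\cite{AKM}. It also uses the simulation argument behind the conflict complexity of~\cite{GLSS}.

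The paper proceeds as follows. Section~\ref{s:setting} defines the problem. Section~\ref{s:upper} states the upper bounds and Section~\ref{s:lower} the lower bounds. Section~\ref{s:ex} illustrates them with two media, and Section~\ref{s:conc} gives conclusions and open questions. All proofs are in the appendix.

\section{Optimal work}\label{s:opt}

We first fix the class of problems and the measure of work. We then bound the minimal work from above and from below.

\subsection{Problem setting}\label{s:setting}

Fix $d\ge2$ and $\kappa\ge2$, and let $\D=(0,1)^d$. Let $u\in H^1_0(\D)$ and the quantity of interest be defined by
\begin{equation}\label{pde}
-\nabla\cdot(a\nabla u)=f\quad\text{in }\D,\qquad g(u)=\int_\D\phi\,u\,dx .
\end{equation}
We call Borel functions $a:\D\to\mathbb R^{d\times d}$ and $f,\phi:\D\to\mathbb R$ \emph{admissible} if
\begin{equation}\label{adm}
\xi\cdot a(x)\xi\ge|\xi|^2,\qquad |a(x)\xi|\le\kappa|\xi|,\qquad |f(x)|\le1,\qquad|\phi(x)|\le1
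\end{equation}
for all $x\in\D$ and $\xi\in\mathbb R^d$. Symmetry of $a$ is not required. For $h=2^{-L}$, let $u_h$ be the Galerkin approximation by continuous piecewise $d$-linear functions on the uniform mesh of size $h$.

We say that $a$ has \emph{microscale} $\delta\in(0,1]$ if
\begin{equation}\label{micro}
\int_{\D\cap(\D-z)}|a(x+z)-a(x)|\,dx\le|z|/\delta\qquad\text{for all }z\in\mathbb R^d,
\end{equation}
where matrices carry the operator norm. This holds if $a$ has Lipschitz constant $1/\delta$. It also holds if $a$ takes arbitrary admissible values on voxels of side at least $2\kappa\sqrt d\,\delta$.

We use the real number model. One unit of work is charged for an arithmetic operation, a comparison, an elementary function (including rounding), a uniform random number, or a point value of $a$, $f$ or $\phi$. The lower bounds count only point values and allow arbitrary adaptive choices. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $d$ and $\kappa$.

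\begin{problem}\label{prob}
Consider randomized algorithms whose output $\mathcal A$ satisfies
\[
\mathbb P\big[|\mathcal A-g(u)|>\tol\big]\le1/4
\]
for all admissible data with microscale $\delta$. Find the infimum, $\work(\delta,\tol)$, of their worst-case expected work.
\end{problem}

\subsection{Upper bounds}\label{s:upper}

The first result does not use~\eqref{micro}.

\begin{theorem}[On the work of one sample]\label{t:sample}
Let $h=2^{-L}$ with $L\ge16$. There is a randomized algorithm that, for all admissible data, returns $Y$ with
\[
\E[Y]=g(u_h),\qquad \Var[Y]\le1,
\]
and has expected work at most $L^{C\log\log L}$.
\end{theorem}

The underlying linear system has about $2^{dL}$ unknowns, so the work is smaller than every positive power of its size as $L\to\infty$.

\begin{theorem}[On the work for a given tolerance]\label{t:upper}
Let $\tol\le2^{-16}$ and $J_*=\log_2(1/(\delta\,\tol))$. Then
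\begin{equation}\label{upper}
\work(\delta,\tol)\le\tol^{-2}\,J_*^{\,C\log\log\min\{J_*,1/\tol\}} .
\end{equation}
\end{theorem}

\begin{corollary}\label{c:random}
Let the data be random and almost surely admissible with microscale $\delta$. Suppose that independent realizations can be evaluated at points at unit cost. Then, for $\tol\le2^{-16}$ and $\alpha\le1/4$, the value $\E[g(u)]$ can be computed within $\tol$ with probability at least $1-\alpha$. The expected work is at most $C\log(1/\alpha)$ times the right-hand side of~\eqref{upper}.
\end{corollary}

\begin{remark}[On the method]
In a multilevel basis, $g(u_h)$ is a multiple of one entry of $\sum_kB^k$, where $\|B\|\le\varrho<1$. Direct sampling of $B^k$ loses a factor of order $L$ for each of the $k$ matrices. We instead split each path of indices at its coarsest point. This expresses a product of length $2k$ through local products of length $k$, so powers of $L$ are lost only $\log k$ times. The same splitting rewrites the whole series in terms of a local matrix of size $\varrho^k$. For $k$ of order $\log L$, that matrix can be sampled with a contracting second moment.
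\end{remark}

\begin{remark}[On quantum solvers]
For meshes that are polynomially fine in $\tol$, the quantum algorithm of~\cite{DP} has cost $\tol^{-1}$ up to logarithms. Theorem~\ref{t:sample} gives the classical cost $\tol^{-2-o(1)}$ for~\eqref{pde}. The gap between these costs is therefore essentially quadratic in every fixed dimension.
\end{remark}

\subsection{Lower bounds}\label{s:lower}

\begin{theorem}[On the work of any algorithm]\label{t:lower}
There is $\varepsilon_*\in(0,2^{-16}]$, depending only on $d$, such that for $\delta,\tol\le\varepsilon_*$ and $J=\log_2(1/\delta)$,
\[
\work(\delta,\tol)\ge\max\Big\{c\,\tol^{-2},\ J^{\,c\log\log\min\{J,1/\tol\}}\Big\}.
\]
The second bound holds even if $a$ is scalar with values in $\{1,2\}$ and $f=\phi$ is a known product of sines.
\end{theorem}

\begin{corollary}\label{c:sharp}
For $\delta\le\tol\le\varepsilon_*$, the exponents of $J$ in Theorems~\ref{t:upper} and~\ref{t:lower} agree up to a constant factor. In particular,
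\begin{align}
\work(\delta,\tol)&=J^{\,\Theta(\log\log(1/\tol))} &&\text{if }J\ge1/\tol,\label{sharp1}\\
\sup_{\delta\le\tol\le\varepsilon_*}\tol^2\,\work(\delta,\tol)&=J^{\,\Theta(\log\log J)} &&\text{as }\delta\to0.\label{sharp2}
\end{align}
No polynomial in $J$ and $1/\tol$ bounds $\work(\delta,\tol)$.
\end{corollary}

\begin{remark}[On the scope of the results]
The constants in the two exponents are not matched. The one in the upper bound is large and grows with $\kappa$, so the results concern complexity and do not yet give a competitive solver. Unbounded contrast and nonlinear quantities of interest are not covered.
\end{remark}

\section{Examples}\label{s:ex}

The first example compares the upper bound with a mesh hierarchy. The second explains the doubly logarithmic exponent.

\subsection{Ex.1}
Let $a$ take the values $1$ and $2$ on voxels of side $\tol^{\,r}$, with an arbitrary joint law. This includes alternating layers. For those, finite elements much larger than a voxel see the arithmetic mean $3/2$ across the layers, whereas the effective value is the harmonic mean $4/3$. A hierarchy of standard finite element meshes must therefore reach the voxel scale, at work of order at least $\tol^{-rd}$. Averaging lattice walks costs $\tol^{-2-2r}$. Corollary~\ref{c:random} gives $\tol^{-2-o(1)}$ for every fixed $r$ and $d$.

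\subsection{Ex.2}
Take two materials whose conductivities differ by $\Delta$. Mix them with a volume fraction that oscillates with amplitude $m^{-1/2}$ on each of $m$ scales. Horizontal and vertical oscillations give effective conductivities that differ by order $\Delta^2$, because the contributions of the scales add up. Each scale is faint, however, and a power of $m$ samples is needed to detect the direction. The two mixtures can now serve as materials for the next stage. After $K$ stages, the difference is at least $c^{2^K}$ and detection takes $m^{cK}$ samples. The difference exceeds $\tol$ until $K$ is of order $\log\log(1/\tol)$. Section~\ref{a:lower} makes this argument precise.

\section{Conclusions}\label{s:conc}

A linear response of a heterogeneous medium of bounded contrast can be computed without resolving the medium. Theorems~\ref{t:sample} and~\ref{t:upper} replace the work $\delta^{-d}$ of a mesh hierarchy by a power of $\log(1/\delta)$, and they retain the Monte Carlo exponent $2$ in the tolerance. Theorem~\ref{t:lower} shows that this power has the right order.

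It remains open whether the subpolynomial factor in~\eqref{upper} can be removed as $\tol\to0$ with $\delta$ fixed. The optimal dependence on the contrast and extensions to nonlinear equations are also open.

\appendix
\section{Derivations and proofs}

\subsection{The multilevel matrix}\label{a:matrix}

\paragraph{The basis.}
For $1\le j\le L$, let $\Lambda_j$ index the interior nodes of the mesh of size $2^{-j}$ that are not nodes of the previous mesh. For $\lambda\in\Lambda_j$, write $|\lambda|=j$ and let $x_\lambda$ be its position.

We use the linear prewavelets of~\cite{CW,GO}. In one dimension, the prewavelet at an odd node has the consecutive nodal values $1,-6,10,-6,1$, folded back at the boundary by odd reflection. Let $\psi_\lambda$ be $2^{j(d/2-1)}$ times the tensor product of prewavelets in the odd coordinates of the node and hat functions of level $j-1$ in its even coordinates. The functions of level $j$ form a uniformly stable basis of the $L^2$-orthogonal complement of the previous finite element space. Put $\mathcal Sv=\sum_\lambda v_\lambda\nabla\psi_\lambda$. The multilevel norm equivalence~\cite{Osw,GO} states that
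\begin{equation}\label{riesz}
c_0|v|^2\le\|\mathcal Sv\|_{L^2}^2\le c_1|v|^2,
\end{equation}
with $c_0,c_1>0$ depending only on $d$.

By construction, $\psi_\lambda$ is supported in $S_\lambda=\{x\in\D:|x-x_\lambda|_\infty\le3\cdot2^{-j}\}$. On each dyadic cube of level $j$, it is a polynomial with
\begin{equation}\label{size}
|\nabla^r\psi_\lambda|\le C2^{j(d/2-1+r)},\qquad r=0,1,2.
\end{equation}

\paragraph{The series.}
The stiffness matrix is $A=\mathcal S^*a\mathcal S$. By~\eqref{adm} and~\eqref{riesz}, $v\cdot Av\ge c_0|v|^2$ and $\|A\|\le c_1\kappa$. With $\omega=c_0/(c_1\kappa)^2$ we obtain
\[
\|I-\omega A\|\le\varrho_0:=\big(1-c_0^2/(c_1\kappa)^2\big)^{1/2}<1 .
\]
The load vector $\mathbf f=(\int f\psi_\lambda)_\lambda$ is $\mathcal S^*$ applied to the field $-e_1\int_0^{x_1}f\,dx_1$, which is bounded by one. The same holds for $\boldsymbol\phi=(\int\phi\psi_\lambda)_\lambda$. Thus $|\mathbf f|,|\boldsymbol\phi|\le\sqrt{c_1}$.

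Add a level $\Lambda_0=\{o,o'\}$ of two indices placed at the center of $\D$, and put $\Lambda=\Lambda_0\cup\dots\cup\Lambda_L$. Define $B$ on $\Lambda$ to equal $I-\omega A$ on the positive levels, and set
\[
B(o,\mu)=\omega_0\boldsymbol\phi_\mu,\qquad B(\lambda,o')=\omega_0\mathbf f_\lambda,\qquad \omega_0=\frac{1-\varrho_0}{4\sqrt{c_1}},
\]
for $|\lambda|,|\mu|\ge1$. All other entries vanish. Then $\|B\|\le\varrho:=(1+\varrho_0)/2$ and
\begin{equation}\label{series}
g(u_h)=\boldsymbol\phi\cdot A^{-1}\mathbf f=\omega\,\omega_0^{-2}\sum_{r\ge0}B^r(o,o').
\end{equation}

\paragraph{Words.}
Let $\bar B=B/\varrho$, and let $\Pi_j$ be the coordinate projection onto the levels $\ge j$. A \emph{word} of length $k\ge0$ is a matrix
\[
G=\Pi_{j_0}B_1\Pi_{j_1}B_2\cdots B_k\Pi_{j_k},\qquad B_r\in\{\bar B,\bar B^T\}.
\]
We call $j_0,\dots,j_k$ its \emph{thresholds}. Words have norm at most one, and products and transposes of words are words. An index $\lambda$ is an \emph{anchor} of $G$ if $|\lambda|\le\min_rj_r$. For an anchor $\lambda$ and $|\mu|\ge|\lambda|$, define the normalized entry
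\[
[G](\lambda,\mu)=2^{d(|\mu|-|\lambda|)/2}\,G(\lambda,\mu).
\]
For a nonnegative function $F$ on such pairs, put
\[
\|F\|_p=\max_{\lambda}\ \max_{i\ge|\lambda|}\Big(2^{-d(i-|\lambda|)}\sum_{\mu\in\Lambda_i}F(\lambda,\mu)^p\Big)^{1/p}.
\]

\begin{lemma}\label{l:mom}
For each $p\in[1,\infty)$ there is $C_p=C_p(d,\kappa)\ge2$ such that every word of length at most $k$, where $k\ge1$, satisfies
\[
\|[G]^2\|_1\le1,\qquad \|[G]^2\|_p\le C_p^k .
\]
\end{lemma}

\begin{proof}
The first bound follows from $\|G\|\le1$. In the rest of the proof, constants may depend on $p$.

For a set $I$ of indices of positive level, let $P_IV=\sum_{\lambda\in I}(\int V\cdot\nabla\psi_\lambda)\nabla\psi_\lambda$. This operator on vector fields is self-adjoint, with $L^2$ norm at most $c_1$. Suppose that $V$ has mean zero and is supported in a dyadic cube $Q$ of level $i$. The terms of level $j>i$ are supported in $7Q$. At each level $j\le i$ there are at most $C$ nonzero terms. By~\eqref{size} and the vanishing mean, each of these has $L^1$ norm at most $C2^{j-i}\|V\|_{L^1}$. Hence $\|P_IV\|_{L^1(\D\setminus7Q)}\le C\|V\|_{L^1}$. The dyadic Calder\'on--Zygmund decomposition now gives weak type $(1,1)$. Interpolation and duality bound $P_I$ on $L^{2p}$, uniformly in $I$ and $L$; see~\cite[Chapters I and II]{Ste}.

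Consider the norm
\[
\|v\|_*=|v_o|+|v_{o'}|+\max_I\Big\|\sum_{\lambda\in I}v_\lambda\nabla\psi_\lambda\Big\|_{L^{2p}} .
\]
Coordinate projections are contractions in this norm. The bound on $P_I$ shows that $\mathcal S^*$ maps $L^{2p}$ boundedly into it. By the representations of $A$, $\mathbf f$ and $\boldsymbol\phi$, both $\bar B$ and $\bar B^T$ are therefore bounded in $\|\cdot\|_*$.

Each $\Lambda_i$ with $i\ge1$ splits into $7^d$ classes with disjoint supports. Moreover, $\|\nabla\psi_\mu\|_{L^{2p}}^{2p}$ is comparable to $2^{d|\mu|(p-1)}$, by~\eqref{riesz}, \eqref{size} and H\"older's inequality. Consequently, for all levels including zero,
\[
2^{di(p-1)}\sum_{\mu\in\Lambda_i}|v_\mu|^{2p}\le C\|v\|_*^{2p},\qquad \|e_\lambda\|_*^{2p}\le C2^{d|\lambda|(p-1)} .
\]
Taking $v=G^Te_\lambda$ proves the claim.
\end{proof}

\paragraph{Splitting at the coarsest index.}
An entry of a word $G$ of length $k$ is a sum over paths $\lambda_0,\dots,\lambda_k$. Classify each path by the first position $s$ at which its level is minimal, and by the index $\nu=\lambda_s$. This gives
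\begin{equation}\label{split}
G=\sum_{s=0}^k\sum_{\nu\in\Lambda}U_{s,|\nu|}\,e_\nu e_\nu^T\,V_{s,|\nu|}.
\end{equation}
Here $U_{s,l}$ consists of the first $s$ factors, with thresholds $\max\{j_r,l+1\}$ for $r<s$ and $\max\{j_s,l\}$ at position $s$. The word $V_{s,l}$ consists of the remaining factors, with thresholds $\max\{j_r,l\}$ for $r\ge s$. Every $\nu\in\Lambda_l$ is an anchor of both $U_{s,l}^T$ and $V_{s,l}$.

\subsection{Sampling the entries of a word}\label{a:word}

Fix a maximal length $k\ge1$. Call $\lambda$ and $\mu$ \emph{neighbors} if
\[
|x_\lambda-x_\mu|_\infty\le6k\,2^{-\min\{|\lambda|,|\mu|\}} .
\]
Let $N_i(\lambda)$ be the set of neighbors of $\lambda$ in $\Lambda_i$. It is nonempty, and
\begin{equation}\label{count}
|N_i(\lambda)|\le P\max\{1,2^{d(i-|\lambda|)}\},\qquad P=(12k+1)^d .
\end{equation}
For $i\ge1$ it is a disjoint union of at most $2^d$ lattice boxes. It can therefore be counted and sampled uniformly with work $C$.

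If $\lambda$ is an anchor of $G$, each step of a contributing path moves the position by at most $6\cdot2^{-|\lambda|}$. Thus $[G]$ is supported on neighbors. For any $F$ supported on neighbors, H\"older's inequality and~\eqref{count} give
\begin{equation}\label{embed}
\|F\|_{r}\le P\|F\|_p\qquad(1\le r\le p).
\end{equation}
We write $p'=p/(p-1)$.

\begin{lemma}\label{l:word}
Fix $p\ge2$ and let $L\ge2$. For every word $G$ of length at most $k$, there are estimators $Y_G(\lambda,\mu)$, defined for anchors $\lambda$ and $|\mu|\ge|\lambda|$ and zero outside neighbors, such that
\[
\E[Y_G]=[G],\qquad\|\Var[Y_G]\|_p\le1 .
\]
One sample of one entry takes work at most $C^k(kL)^{C\log(2k)}$, where $C$ may depend on $p$.
\end{lemma}

\begin{proof}
We treat the lengths up to $\min\{2^r,k\}$ by induction on $r$. Write $F_G=\E[Y_G^2]$.

Words of length zero are known exactly. For length one, evaluate the integral in the entry of $B$ at one uniform point of $S_\mu$, and multiply by $|S_\mu|$. Entries between two indices of level zero vanish. By~\eqref{size}, the normalized estimator is bounded by $C$. An average of $CP$ copies has the required variance.

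Suppose that the claim holds for $r$. By Lemma~\ref{l:mom}, the estimators constructed so far satisfy $\|F_G\|_p\le\Theta:=C_p^{2^r}+1$. Write a longer word as $G=G_1G_2$, with both lengths at most $2^r$, and apply~\eqref{split} to $G_2$. For an anchor $\lambda\in\Lambda_j$ and $\mu\in\Lambda_i$, this gives
\begin{equation}\label{rec}
[G](\lambda,\mu)=\sum_{(s,l,t)}\ \sum_{\nu\in N_l(\mu)}2^{-d(t-l)}\!\!\sum_{\zeta\in N_t(\nu)}[G_1](\lambda,\zeta)\,[U_{s,l}^T](\nu,\zeta)\,[V_{s,l}](\nu,\mu).
\end{equation}
The triples satisfy $j\le l\le i$ and $l\le t\le L$. There are at most $Z_1=(k+1)(L+1)^2$ of them.

Choose the triple, then $\nu$, then $\zeta$, each uniformly. Replace the three entries by independent estimators, and divide the chosen term by its probability. The result is unbiased. By~\eqref{count}, its second moment is at most
\begin{equation}\label{second}
Z_1P^2\sum_{(s,l,t)}\sum_{\nu\in N_l(\mu)}\Gamma(\nu)F_{V_{s,l}}(\nu,\mu),
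\end{equation}
where
\[
\Gamma(\nu)=2^{-d(t-l)}\sum_{\zeta\in N_t(\nu)}F_{G_1}(\lambda,\zeta)F_{U_{s,l}^T}(\nu,\zeta).
\]
Fix $\lambda$ and the triple. H\"older's inequality and~\eqref{embed} give
\[
\Gamma(\nu)^p\le(P\Theta)^p\,2^{-d(t-l)}\sum_{\zeta\in N_t(\nu)}F_{G_1}(\lambda,\zeta)^p .
\]
Each $\zeta$ has at most $P$ neighbors of level $l$, so $2^{-d(l-j)}\sum_{\nu\in\Lambda_l}\Gamma(\nu)^p\le P^{p+1}\Theta^{2p}$. It follows that
\begin{align*}
&2^{-d(i-j)}\sum_{\mu\in\Lambda_i}\Big(\sum_{\nu\in N_l(\mu)}\Gamma(\nu)F_{V_{s,l}}(\nu,\mu)\Big)^p\\
&\qquad\le P^{p-1}\,2^{-d(l-j)}\sum_{\nu\in\Lambda_l}\Gamma(\nu)^p\;2^{-d(i-l)}\sum_{\mu\in\Lambda_i}F_{V_{s,l}}(\nu,\mu)^p
\le P^{2p}\Theta^{3p}.
\end{align*}
Hence~\eqref{second} has $\|\cdot\|_p$ norm at most $Z_1^2P^4\Theta^3$. For neighbors $\lambda,\mu$, let $Y_G$ be the average of $\lceil Z_1^2P^4\Theta^3\rceil$ independent copies. Otherwise let it be zero. This completes the induction.

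The step from $r$ to $r+1$ multiplies the work by at most $(kL)^CC^{2^r}$. The product over $r<\lceil\log_2k\rceil$ gives the stated bound.
\end{proof}

\subsection{Summing the series}\label{a:sum}

This section proves Theorem~\ref{t:sample}.

\paragraph{A local transfer matrix.}
Let $k\ge1$ be chosen later. Apply~\eqref{split} to $\bar B^k$, with all thresholds zero. On $\Lambda\times\{0,\dots,k\}$, define
\[
T\big((\lambda,s),(\mu,s')\big)=\varrho^k\,\big(V_{s,|\lambda|}U_{s',|\mu|}\big)(\lambda,\mu).
\]
Since $V_{s,0}=\bar B^{k-s}$ and $U_{0,0}=I$, equation~\eqref{split} gives, for $r\ge1$,
\[
T^r\big((o,s),(o',0)\big)=\varrho^{kr}\,\bar B^{kr-s}(o,o')=\varrho^sB^{kr-s}(o,o').
\]
Every nonnegative integer is uniquely of the form $kr-s$ with $r\ge1$ and $1\le s\le k$. Thus~\eqref{series} becomes
\begin{equation}\label{lift}
g(u_h)=\omega\,\omega_0^{-2}\sum_{s=1}^k\varrho^{-s}\sum_{r\ge1}T^r\big((o,s),(o',0)\big).
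\end{equation}

For fixed levels and fixed $s,s'$, the entries of $\varrho^{-k}T$ belong to one word of length at most $2k$. The coarser of the two indices is an anchor of that word or of its transpose. We use Section~\ref{a:word} with $2k$ in place of $k$, so now $P=(24k+1)^d$.

Choose $p\ge2$ so that $C_2^{4/p}\le\varrho^{-1}$. This choice depends only on $d$ and $\kappa$. Interpolating Lemma~\ref{l:mom} between the exponents $1$ and $2$ gives $\|[G]^2\|_{p'}\le(C_2^{2k})^{2/p}\le\varrho^{-k}$. By~\eqref{embed}, the second moments $F=\E[Y_G^2]$ from Lemma~\ref{l:word} satisfy
\begin{equation}\label{three}
\|F\|_1\le1+P,\qquad\|F\|_{p'}\le\varrho^{-k}+P,\qquad\|F\|_p\le R_0:=\lceil C_p^{2k}\rceil+1 .
\end{equation}
In each of these norms the sum runs over the finer index.

\paragraph{One step.}
From a state $\sigma=(\lambda,s)$ with $|\lambda|=j$, generate a new state and a weight as follows. Let $Z=(L+1)(k+1)$.
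\begin{enumerate}
\item Choose $(i,s')$ uniformly in $\{0,\dots,L\}\times\{0,\dots,k\}$. Put $N=N_i(\lambda)$. Let $R=R_0$ if $i>j$, and $R=1$ otherwise.
\item Draw $\mu_1,\dots,\mu_R$ independently and uniformly from $N$. Use Lemma~\ref{l:word} to obtain independent unbiased estimates $t_n$ of $T(\sigma,(\mu_n,s'))$.
\item Choose $n$ with probability $t_n^2/\sum_lt_l^2$. Return the state $(\mu_n,s')$ and the weight
\[
w=\frac{Z|N|}{R}\,\frac{\sum_lt_l^2}{t_n}.
\]
If all $t_l$ vanish, return $w=0$ and any state.
\end{enumerate}
Let $1_\tau$ indicate that the returned state is $\tau=(\mu,s')$, where $|\mu|=i$. Averaging first over $n$ gives $\E[w1_\tau]=T(\sigma,\tau)$. Put $M(\sigma,\tau)=\E[w^21_\tau]$. This vanishes unless $\mu\in N$. For $\mu\in N$, the same averaging gives
\begin{align}
M(\sigma,\tau)&\le\frac{Z|N|^2}{R^2}\sum_{n=1}^R\E\Big[1_{\{\mu_n=\mu\}}\sum_{l=1}^Rt_l^2\ \Big|\ i,s'\Big]\notag\\
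&=Z\varrho^{2k}\,2^{-d|i-j|}\Big(\frac{|N|}{R}F(\lambda,\mu)+\frac{R-1}{R}\sum_{\mu'\in N}F(\lambda,\mu')\Big).\label{M}
\end{align}
Here $F(\lambda,\mu)$ denotes the second moment of the normalized estimator, whichever index is the anchor.

\paragraph{Contraction of second moments.}
For a nonnegative row vector $m$ on the states, let
\[
\|m\|=\max_{i,s}\Big(2^{-di}\sum_{\mu\in\Lambda_i}m(\mu,s)^p\Big)^{1/p}.
\]
Fix a source class $(j,s)$ and a target class $(i,s')$. Suppressing $s$ and $s'$, put $m'(\mu)=\sum_{\lambda\in N_j(\mu)}m(\lambda)M(\lambda,\mu)$.

Suppose first that $i>j$. By~\eqref{count}, \eqref{three} and~\eqref{M}, $M(\lambda,\mu)\le Z\varrho^{2k}(PF(\lambda,\mu)/R_0+1+P)$ on neighbors. Hence
\[
\Big(2^{-d(i-j)}\sum_{\mu\in\Lambda_i}M(\lambda,\mu)^p\Big)^{1/p}\le3ZP^2\varrho^{2k}.
\]
Since $|N_j(\mu)|\le P$, we obtain
\[
2^{-di}\sum_\mu m'(\mu)^p\le P^{p-1}\,2^{-di}\sum_\lambda m(\lambda)^p\sum_\mu M(\lambda,\mu)^p\le\big(3ZP^3\varrho^{2k}\|m\|\big)^p .
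\]

Suppose next that $i\le j$. Then $R=1$ and $|N|\le P$. Equations~\eqref{three} and~\eqref{M}, with H\"older's inequality, give
\[
m'(\mu)\le ZP\varrho^{2k}(\varrho^{-k}+P)\Big(2^{-d(j-i)}\sum_{\lambda\in N_j(\mu)}m(\lambda)^p\Big)^{1/p}.
\]
Each $\lambda$ occurs for at most $P$ indices $\mu$, so $2^{-di}\sum_\mu m'(\mu)^p\le(2ZP^3\varrho^k\|m\|)^p$.

Summing over the $Z$ source classes yields
\[
\|mM\|\le3Z^2P^3\varrho^k\,\|m\| .
\]
Let $k$ be the smallest positive integer for which this factor is at most $1/4$. Then $k\le C\log L$.

\paragraph{The estimator.}
For each $s\in\{1,\dots,k\}$, independently, draw $r\ge1$ with probability $2^{-r}$. Take $r$ steps from $(o,s)$, using fresh randomness in each. If the final state is $(o',0)$, let $X_s$ be $2^r$ times the product of the weights. Otherwise let $X_s=0$. The indicator vector of $(o,s)$ has norm one, and the entries of $m$ at level zero are bounded by $\|m\|$. Therefore
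\[
\E[X_s^2]\le\sum_{r\ge1}2^r4^{-r}=1,\qquad \E[X_s]=\sum_{r\ge1}T^r\big((o,s),(o',0)\big).
\]
By~\eqref{lift}, $\omega\omega_0^{-2}\sum_s\varrho^{-s}X_s$ has mean $g(u_h)$ and variance at most $C\varrho^{-2k}$. Let $Y$ be the average of $\lceil C\varrho^{-2k}\rceil$ copies. Each $X_s$ takes two steps on average, so the expected work is at most
\[
C\varrho^{-2k}\,k\,R_0\,C^{2k}(2kL)^{C\log(4k)}\le L^{C\log\log L}.
\]
This proves Theorem~\ref{t:sample}.\qed

\subsection{The bias and the total work}\label{a:bias}

This section proves Theorem~\ref{t:upper} and Corollary~\ref{c:random}. The next estimate follows from standard arguments; we include it to track the dependence on $\delta$.

\begin{lemma}\label{l:bias}
There is $q_1=q_1(d,\kappa)\in(0,1/2)$ such that $|g(u)-g(u_h)|\le C(h/\delta)^{q_1}$ for all admissible data with microscale $\delta\ge h$.
\end{lemma}

\begin{proof}
Extend $u$ and $f$ by odd reflections to the torus $\mathbb R^d/(2\mathbb Z)^d$. Extend $a$ by $a(\mathsf Rx)=\mathsf Ra(x)\mathsf R$ for each coordinate reflection $\mathsf R$. The equation then holds on the torus. By Meyers' estimate~\cite{Mey}, there is $p_0\in(2,\infty)$, depending only on $d$ and $\kappa$, with $\|\nabla u\|_{L^{p_0}}\le C$. Put $q_1=1/2-1/p_0$.

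Let a superscript $z$ denote translation by $z$. From~\eqref{micro} we have $\|a^z-a\|_{L^1}\le C|z|/\delta$ on the torus. Test the equation for $u^z-u$ with $u^z-u$. For $|z|\le\delta$ this gives
\[
\|\nabla u^z-\nabla u\|_{L^2}\le|z|\,\|f\|_{L^2}+\|a^z-a\|_{L^{1/q_1}}\|\nabla u\|_{L^{p_0}}\le C(|z|/\delta)^{q_1}.
\]
Let $v$ be the convolution of $u$ with a radial mollifier of radius $h$. It is odd across the faces, so it vanishes on $\partial\D$. The last estimate implies
\[
\|\nabla(u-v)\|_{L^2}+h\|\nabla^2v\|_{L^2}\le C(h/\delta)^{q_1}.
\]
First-order finite element approximation of $v$, C\'ea's lemma and Poincar\'e's inequality finish the proof.
\end{proof}

Choose an integer $L$ with $J_*\le L\le CJ_*$ such that the bias in Lemma~\ref{l:bias} is at most $\tol/4$.

If $\tol\le1/L$, use the estimator of Theorem~\ref{t:sample}. In this case $\min\{J_*,1/\tol\}=J_*$.

If $\tol>1/L$, truncate~\eqref{series} at $k=\lceil C\log(1/\tol)\rceil$, so that the remainder is at most $\tol/4$. Estimate the terms $B^r(o,o')=\varrho^r[\bar B^r](o,o')$ independently by Lemma~\ref{l:word} with $p=2$. The resulting sum has variance at most $C$. Since $C^k\le L^C$, its work is at most $L^{C\log\log(1/\tol)}$. In this case $\min\{J_*,1/\tol\}\ge c/\tol$.

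In both cases we have an estimator with bias at most $\tol/2$, variance at most $C$, and expected work at most $J_*^{\,C\log\log\min\{J_*,1/\tol\}}$. Averaging $\lceil C\,\tol^{-2}\rceil$ copies and applying Chebyshev's inequality proves Theorem~\ref{t:upper}.

For Corollary~\ref{c:random}, use a new realization of the data in each copy. The variance stays bounded because $|g(u)|\le C$. The median of $\lceil C\log(1/\alpha)\rceil$ independent averages has the required failure probability.\qed

\subsection{The lower bound}\label{a:lower}

This section proves Theorem~\ref{t:lower} and Corollary~\ref{c:sharp}. Its constants depend only on $d$.

For $a=I$ and $f=\prod_r\sin(\pi x_r)$, Problem~\ref{prob} is the integration of an arbitrary bounded function $\phi$ against a fixed positive weight. Bakhvalov's classical bound for this problem is $c\,\tol^{-2}$ evaluations; see~\cite{Nov}. It remains to prove the bound in terms of $J$.

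\subsubsection{The media}
Let $J$ be large, let $m=\lceil\sqrt J\rceil$, and let $b$ be the power of two in $[J^9,2J^9)$. We define random \emph{cells}, that is, cubes filled with a scalar coefficient. Each cell has a rank $r\ge0$ and a type in $\{+1,-1\}$.

A cell of rank zero has $a=1$ for type $+$ and $a=2$ for type $-$. A cell of rank $r\ge1$ has direction $e_1$ for type $+$ and $e_2$ for type $-$. It is built as follows.
\begin{enumerate}
\item Subdivide the cube $m$ times, dividing each cube into $b^d$ children. Give each cube $Q$ of generation $0,\dots,m-1$ an independent fair sign $\zeta_Q$. Its children form $b$ slabs normal to the direction of the cell. Those in slab $t$ receive the label $(-1)^t\zeta_Q$.
\item For a cube $Q$ of generation $m$, let $S(Q)$ be $m^{-1/2}$ times the sum of the $m$ labels along its line of descent. Put $\beta(Q)=\frac12\sin S(Q)$.
\item Divide each such $Q$ into $b$ slabs normal to $e_1$. Give the slabs independent types of mean $\beta(Q)$. Fill the $b^{d-1}$ cubes of each slab with independent cells of rank $r-1$ and of the type of that slab.
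\end{enumerate}
Draw a fair sign $s$. Fill the $b^d$ children of $\D$ with independent cells of rank $K$ and type $s$, where $1\le K\le\log_2\log J$ is chosen below. The voxel side is $b^{-1-K(m+1)}$, which exceeds $\sqrt d\,2^{-J}$ for large $J$. Every realization therefore has microscale $\delta$.

\subsubsection{The effective matrices}
For a random diagonal matrix $H$ with $I\le H\le2I$, let $\Lam_i(H)$ be the diagonal matrix with $i$th entry $1/\E[1/H_{ii}]$ and other entries $\E[H_{ll}]$. It also lies between $I$ and $2I$. By the tower property, $\Lam_i$ can be computed by successive conditioning.

Let $H_0^+=I$ and $H_0^-=2I$. Given $H_{r-1}^\pm$, let $H(\beta)$ be $\Lam_1$ of their mixture with probabilities $(1\pm\beta)/2$. Define
\[
H_r^+=\Lam_1(H(\beta)),\qquad H_r^-=\Lam_2(H(\beta)),
\]
where $\beta=\frac12\sin S$ and $S$ is $m^{-1/2}$ times a sum of $m$ independent fair signs. For $m\ge4$,
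\[
\Var[\beta]=\tfrac18\big(1-\cos^m(2/\sqrt m)\big)\ge\tfrac18(1-e^{-2})\ge\tfrac1{10}.
\]
Put $y_r^\pm=1/(H_r^\pm)_{11}$ and $\Delta_r=|y_r^+-y_r^-|$. The variable $y=1/H(\beta)_{11}$ lies in $[1/2,1]$ and is affine in $\beta$, with slope of modulus $\Delta_{r-1}/2$. Moreover, $y_r^+=\E[y]$ and $y_r^-=1/\E[1/y]$. Hence
\[
\Delta_r=y_r^+y_r^-\,\E\Big[\frac{(y-\E[y])^2}{y\,\E[y]^2}\Big]\ge\frac{\Var[y]}{4}\ge\frac{\Delta_{r-1}^2}{160}.
\]
Since $\Delta_0=1/2$, we obtain $|(H_K^+)_{11}-(H_K^-)_{11}|\ge\Delta_K\ge320^{-2^K}$.

For $n\in\{1,2\}$, take $f=\phi=\sin(n\pi x_1)\prod_{l\ge2}\sin(\pi x_l)$. For a constant diagonal coefficient $H$, the quantity of interest is
\[
\bar g(H)=2^{-d}\pi^{-2}\big(\operatorname{tr}H+(n^2-1)H_{11}\big)^{-1}.
\]
The expressions in parentheses for $n=1$ and $n=2$ differ by $3H_{11}$. Thus at least one $n$ gives
\begin{equation}\label{gap}
|\bar g(H_K^+)-\bar g(H_K^-)|\ge c_2\,320^{-2^K},
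\end{equation}
with $c_2=c_2(d)\in(0,1]$. We fix this $n$.

\subsubsection{The homogenization error}
Write $\langle\cdot\rangle_Q$ for the average over a cube $Q$. We say that $a$ has \emph{defect} $\eta$ relative to $H$ on $Q$ if the following holds. For each $\xi\in\mathbb R^d$, there are $w\in H^1_0(Q)$ and a field $\tau\in L^2(Q)^d$, whose extension by zero is divergence free, such that
\[
\langle a|\xi+\nabla w|^2\rangle_Q\le(1+\eta)\,\xi\cdot H\xi,\qquad
\langle a^{-1}|\xi+\tau|^2\rangle_Q\le(1+\eta)\,\xi\cdot H^{-1}\xi .
\]
We call $w$ and $\tau$ the correctors for $\xi$.

\begin{lemma}\label{l:lam}
Let $1\le a\le2$, and let $H,H^1,\dots,H^b$ be diagonal matrices between $I$ and $2I$. Suppose that $a$ has defect $\eta\ge0$ relative to $H^t$ on every child of $Q$ in the $t$th slab normal to $e_i$. Suppose also that, for all $t_0\le b$ and $l\ne i$,
\begin{equation}\label{disc}
\Big|\sum_{t\le t_0}\Big(\frac1{H^t_{ii}}-\frac1{H_{ii}}\Big)\Big|\le b^{2/3},\qquad
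\Big|\sum_{t\le t_0}(H^t_{ll}-H_{ll})\Big|\le b^{2/3}.
\end{equation}
Then $a$ has defect $(1+\eta)(1+Cb^{-1/3})-1$ relative to $H$ on $Q$.
\end{lemma}

\begin{proof}
Rescale $Q$ to the unit cube, and let $\tilde H(x_i)=H^t$ on slab $t$. Define
\[
\varphi_i(x_i)=\int_0^{x_i}\big(H_{ii}/\tilde H_{ii}-1\big),\qquad
\varphi_l(x_i)=\int_0^{x_i}\big(\tilde H_{ll}/H_{ll}-1\big)\quad(l\ne i).
\]
These functions are $1$-Lipschitz, and by~\eqref{disc} they are bounded by $2b^{-1/3}$. Let $\chi=\min\{1,b^{1/3}\operatorname{dist}(\cdot,\partial Q)\}$, and put
\[
w=\xi_i\chi\varphi_i,\qquad
\tau=\sum_{l\ne i}\xi_l\big(\partial_i(\chi\varphi_l)e_l-\partial_l(\chi\varphi_l)e_i\big).
\]
Then $w\in H_0^1(Q)$, the extension of $\tau$ is divergence free, and $|\nabla w|+|\tau|\le C|\xi|$.

On each child where $\chi\equiv1$, the vectors $\xi+\nabla w$ and $\xi+\tau$ are constant. Their energies with respect to $\tilde H$ and $\tilde H^{-1}$ are, respectively,
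\[
\xi_i^2\frac{H_{ii}^2}{\tilde H_{ii}}+\sum_{l\ne i}\xi_l^2\tilde H_{ll},\qquad
\frac{\xi_i^2}{\tilde H_{ii}}+\sum_{l\ne i}\xi_l^2\frac{\tilde H_{ll}}{H_{ll}^2}.
\]
By~\eqref{disc}, the averages of these expressions over $Q$ are $\xi\cdot H\xi$ and $\xi\cdot H^{-1}\xi$, up to $Cb^{-1/3}|\xi|^2$. On each such child, add its correctors for the constant vectors to $w$ and $\tau$. The other children have total volume at most $Cb^{-1/3}$, so they contribute at most $Cb^{-1/3}|\xi|^2$.
\end{proof}

We apply the lemma from the voxels upward. Cells of rank zero have defect zero. To a cube of generation $m$ we assign $H(\beta(Q))$. To each earlier cube we assign $\Lam_i$ of the fair mixture of the two matrices that alternate among its slabs, where $e_i$ is the direction of the cell. The whole cell of rank $r$ then receives $H_r^\pm$.

For alternating slabs, the sums in~\eqref{disc} are at most one. For the independent slabs of step~3, Hoeffding's maximal inequality shows that~\eqref{disc} fails with probability at most $2\exp(-2b^{1/3})$. There are at most $2^{dJ}$ such cubes, and $b^{1/3}\ge J^3$. For large $J$, condition~\eqref{disc} therefore holds everywhere with probability at least $0.99$. There are $K(m+1)\le J$ subdivisions. On this event, each cell of rank $K$ thus has defect $\eta\le CJ^{-2}$ relative to $H=H_K^s$.

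Since $f=\phi$, we have
\[
g(u)=\max_{v\in H_0^1(\D)}\Big(2\int fv-\int a|\nabla v|^2\Big)=\min_{-\nabla\cdot\sigma=f}\int a^{-1}|\sigma|^2 .
\]
Let $\bar u$ be the smooth solution for the constant coefficient $H$. For each child $Q$ of $\D$ with center $x_Q$, let $w_Q$ be the corrector for $\nabla\bar u(x_Q)$ and $\tau_Q$ the corrector for $H\nabla\bar u(x_Q)$. Use the test fields $v=\bar u+\sum_Qw_Q$ and $\sigma=H\nabla\bar u+\sum_Q\tau_Q$. On $Q$ we have $|\nabla\bar u-\nabla\bar u(x_Q)|\le C/b$, and Poincar\'e's inequality gives $\|\sum_Qw_Q\|_{L^2}\le C/b$. The two principles bound $g(u)$ from below and above, with the result
\begin{equation}\label{hom}
|g(u)-\bar g(H_K^s)|\le C(\eta+b^{-1})\le CJ^{-2}.
\end{equation}

\subsubsection{The cost of finding the type}
The positions of the cells are deterministic. An \emph{$r$-algorithm} is a randomized algorithm that may ask for the types of cells of rank $r$. Evaluating $a$ is a query of rank zero. Expectations below include the randomness of the medium.

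\begin{lemma}\label{l:sim}
Let $1\le r\le K$. An $(r-1)$-algorithm with $N$ expected queries can be simulated by an $r$-algorithm with at most $5m^{-1/6}N$ expected queries. The joint law of the output and $s$ is unchanged.
\end{lemma}

\begin{proof}
Given all types of rank $r$, the interiors of the cells of that rank are independent, with laws that depend only on their own types. A query of rank $r-1$ reveals the type of one slab from step~3. Repeated queries to a slab are answered from memory.

Fix $t$ distinct slabs in one cell, lying in cubes $Q_1,\dots,Q_t$ of generation $m$. If the cell has type $\pm$, the answers $z_1,\dots,z_t$ have probability
\[
P_\pm(z)=\E_\pm\Big[\prod_{l=1}^t\frac{1+z_l\beta(Q_l)}2\Big].
\]
The union of the lines of descent of the $Q_l$ has at most $t-1$ branching cubes. Every other ancestor $Q$ has exactly one child in this union. Couple $\zeta_Q$ in the two models, by a deterministic change of sign, so that this child has the same label in both. Then the two values of each $\beta(Q_l)$ differ by at most $t/\sqrt m$. Since $|\beta|\le1/2$, it follows that
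\[
|\log P_+(z)-\log P_-(z)|\le2t^2/\sqrt m .
\]
Let $p_\pm$ be the conditional probability that the $t$th answer is $+1$, given the earlier answers. Applying the last bound for $t$ and $t-1$ gives $|p_+-p_-|\le4t^2/\sqrt m$. This holds for every history, so it also applies to adaptively chosen slabs.

The simulation answers the $t$th new query in a cell as follows. It draws a uniform number $U$. The answer is $+1$ exactly when $U\le p_\pm$, with the sign given by the type of the cell. If the type is not yet known, the simulation asks for it only when $U$ lies between $p_+$ and $p_-$, or when $t>m^{1/6}$. In the remaining case the answer does not depend on the type. The answers thus have exactly the correct conditional law.

While $t\le m^{1/6}$, each answer causes a query with conditional probability at most $4m^{-1/6}$. The number of cells that reach $t>m^{1/6}$ is at most $m^{-1/6}$ times the number of answers. Adding the two contributions proves the lemma.
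\end{proof}

\subsubsection{Choice of the rank}
Put $\varepsilon=\max\{\tol,1/J\}$, and let $K$ be the largest integer with $c_2\,320^{-2^K}\ge4\varepsilon$. If $\varepsilon_*$ is small enough, then
\[
\max\{1,c\log\log(1/\varepsilon)\}\le K\le\log_2\log J,
\]
and the right-hand side of~\eqref{hom} is less than $\varepsilon$.

Consider an algorithm for Problem~\ref{prob} that uses at most $N$ expected evaluations of $a$ on every input. Guess $s$ by choosing the value $\bar g(H_K^\pm)$ nearest to its output. By~\eqref{gap} and~\eqref{hom}, the guess is correct with probability at least $0.74$.

Apply Lemma~\ref{l:sim} $K$ times. We obtain a $K$-algorithm with the same success probability and at most $(5m^{-1/6})^KN$ expected queries. Until its first query, its behavior is independent of $s$. Its success probability is therefore at most $1/2+(5m^{-1/6})^KN$. For large $J$, this gives
\[
N\ge\tfrac15\big(m^{1/6}/5\big)^K\ge J^{K/13}\ge J^{\,c\log\log(1/\varepsilon)} .
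\]
This proves Theorem~\ref{t:lower}.

For Corollary~\ref{c:sharp}, note that $J\le J_*\le2J$ when $\delta\le\tol$. If $J\ge1/\tol$, then $\tol^{-2}\le J^2$, and~\eqref{sharp1} follows. The upper bound in~\eqref{sharp2} is Theorem~\ref{t:upper}. The lower bound in~\eqref{sharp2} and the final assertion follow by taking $\tol=1/J$ in Theorem~\ref{t:lower}.\qed

\begin{thebibliography}{99}
\bibitem{ABS} Abdulle, A., Barth, A., Schwab, C.: Multilevel Monte Carlo methods for stochastic elliptic multiscale PDEs. Multiscale Model. Simul. 11, 1033--1070 (2013)
\bibitem{AKP} Andoni, A., Krauthgamer, R., Pogrow, Y.: On solving linear systems in sublinear time. In: Proc. ITCS (2019)
\bibitem{AKM} Armstrong, S., Kuusi, T., Mourrat, J.-C.: Quantitative Stochastic Homogenization and Large-Scale Regularity. Springer (2019)
\bibitem{BSZ} Barth, A., Schwab, C., Zollinger, N.: Multi-level Monte Carlo finite element method for elliptic PDEs with stochastic coefficients. Numer. Math. 119, 123--161 (2011)
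\bibitem{BH} Bebendorf, M., Hackbusch, W.: Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients. Numer. Math. 95, 1--28 (2003)
\bibitem{BJL} Blanchet, J., Jin, J., Liu, H.: Exact simulation of multivariate diffusions and bridges. arXiv:2610.11330 (2026)
\bibitem{CW} Chui, C.K., Wang, J.-Z.: On compactly supported spline wavelets and a duality principle. Trans. Amer. Math. Soc. 330, 903--915 (1992)
\bibitem{CGST} Cliffe, K.A., Giles, M.B., Scheichl, R., Teckentrup, A.L.: Multilevel Monte Carlo methods and applications to elliptic PDEs with random coefficients. Comput. Vis. Sci. 14, 3--15 (2011)
\bibitem{DP} Deiml, M., Peterseim, D.: Quantum realization of the finite element method. arXiv:2403.19512 (2024)
\bibitem{FL} Forsythe, G.E., Leibler, R.A.: Matrix inversion by a Monte Carlo method. Math. Tables Aids Comput. 4, 127--129 (1950)
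\bibitem{FKV} Frieze, A., Kannan, R., Vempala, S.: Fast Monte-Carlo algorithms for finding low-rank approximations. J. ACM 51, 1025--1041 (2004)
\bibitem{GLSS} Gavinsky, D., Lee, T., Santha, M., Sanyal, S.: A composition theorem for randomized query complexity via max-conflict complexity. In: Proc. ICALP (2019)
\bibitem{GL} Gharibian, S., Le Gall, F.: Dequantizing the quantum singular value transformation: hardness and applications to quantum chemistry and the quantum PCP conjecture. In: Proc. STOC (2022)
\bibitem{Gil08} Giles, M.B.: Multilevel Monte Carlo path simulation. Oper. Res. 56, 607--617 (2008)
\bibitem{GO} Griebel, M., Oswald, P.: Tensor product type subspace splittings and multilevel iterative methods for anisotropic problems. Adv. Comput. Math. 4, 171--206 (1995)
\bibitem{HNST} Haji-Ali, A.-L., Nobile, F., von Schwerin, E., Tempone, R.: Optimization of mesh hierarchies in multilevel Monte Carlo samplers. arXiv:1403.2480 (2014)
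\bibitem{Hei98} Heinrich, S.: Monte Carlo complexity of global solution of integral equations. J. Complexity 14, 151--175 (1998)
\bibitem{Hei06} Heinrich, S.: The randomized information complexity of elliptic PDE. J. Complexity 22, 220--249 (2006)
\bibitem{KNSV} Kirchner, K., Nobile, F., Schwab, C., Vanzan, T.: Optimized multilevel Monte Carlo methods in Banach spaces. arXiv:2605.24620 (2026)
\bibitem{MP} M\aa lqvist, A., Peterseim, D.: Localization of elliptic multiscale problems. Math. Comp. 83, 2583--2603 (2014)
\bibitem{Mey} Meyers, N.G.: An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. Ann. Scuola Norm. Sup. Pisa 17, 189--206 (1963)
\bibitem{Mil} Milton, G.W.: The Theory of Composites. Cambridge University Press (2002)
\bibitem{Mou} Mourrat, J.-C.: Efficient methods for the estimation of homogenized coefficients. Found. Comput. Math. 19, 435--483 (2019)
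\bibitem{Nov} Novak, E.: Deterministic and Stochastic Error Bounds in Numerical Analysis. Lecture Notes in Math. 1349, Springer (1988)
\bibitem{Osw} Oswald, P.: Multilevel Finite Element Approximation. Teubner (1994)
\bibitem{Owh} Owhadi, H.: Multigrid with rough coefficients and multiresolution operator decomposition from hierarchical information games. SIAM Rev. 59, 99--149 (2017)
\bibitem{RG} Rhee, C.-H., Glynn, P.W.: Unbiased estimation with square root convergence for SDE models. Oper. Res. 63, 1026--1043 (2015)
\bibitem{SSJC} Sawhney, R., Seyb, D., Jarosz, W., Crane, K.: Grid-free Monte Carlo for PDEs with spatially varying coefficients. ACM Trans. Graph. 41(4) (2022)
\bibitem{Ste} Stein, E.M.: Singular Integrals and Differentiability Properties of Functions. Princeton University Press (1970)
\bibitem{TSGU} Teckentrup, A.L., Scheichl, R., Giles, M.B., Ullmann, E.: Further analysis of multilevel Monte Carlo methods for elliptic PDEs with random coefficients. Numer. Math. 125, 569--600 (2013)
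\bibitem{VdN} Van den Nest, M.: Simulating quantum computers with probabilistic methods. Quantum Inf. Comput. 11, 784--812 (2011)
\end{thebibliography}

\end{document}
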